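\documentclass[a4paper,11pt]{scrartcl}
\usepackage{amsmath,amssymb}
\usepackage{tcolorbox}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\addtokomafont{disposition}{\rmfamily\boldmath}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\Vv}{V_{\rm vac}}
\newcommand{\Iv}{I_{\rm vac}}

\begin{document}

\begin{center}
{\Large\bfseries The Mandelstam Representation for planar Graphs to all Orders}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that planar 4-point Feynman graphs with massive lines obey Mandelstam's double dispersion relation at any loop order. The only kinematic assumption is $p_i^2\le \mu_i^2+\mu_{i+1}^2$, where $\mu_i$ and $\mu_{i+1}$ are the lightest masses on the two sides of the graph next to leg $i$. This includes the scattering of the lightest particles of a theory, and for equal masses it cannot be relaxed. Spin and UV divergences are allowed. The proof rescales the Schwinger parameters by a complex harmonic function on the dual graph. It also gives an all-order analyticity domain for planar $n$-point functions.
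\end{abstract}

\tableofcontents

\section{Prologue}

A dispersion relation can only be written down once all singularities on the physical sheet are known. For 2-point functions the spectrum supplies this information. For higher point functions the Landau equations supply candidates, and one has to decide which of them are present. Zwicky's lectures \cite{Zwicky} give a criterion for real momenta and Feynman parameters in $[0,1]$. They leave undecided the other solutions, complex momenta and the singularities of mixed type, and they note that the Mandelstam representation lacks a general proof even in perturbation theory (PT). Here we treat these questions for planar graphs.

\subsection{Introduction}

Mandelstam conjectured in 1958 that a $2\to2$ amplitude is analytic in $s$ and $t$ jointly, apart from poles and cuts at real $s$, $t$ and $u$ \cite{M58}. For the 1-loop box this holds if the external masses are small enough \cite{M59,Tarski}. All-order proofs were proposed soon afterwards \cite{Eden,LPT}. They turned out to be incomplete when isolated real points (acnodes) and cusps were found on the Landau curve of a planar 2-loop graph \cite{acnode,ELOP}. Later results include proofs for particular graphs of ladder type, e.g.\ \cite{Petrina}, sufficient conditions on Landau curves \cite{Enolskii} and explicit low-order computations, e.g.\ \cite{CHH}.

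For the lightest particles of a theory the conjecture is now called lightest particle maximal analyticity. It is an input of the S-matrix bootstrap, e.g.\ \cite{TZ}, and its proof in PT is posed as an open problem by Correia, Sever and Zhiboedov \cite{CSZ}. They point out one difficulty: a graph with light external legs has subgraphs which, taken alone, violate the conjecture.

For planar graphs half of the statement is classical. The invariants $s$ and $t$ enter the parametric integrand with coefficients of the same sign, so that there is no singularity for $\im s\,\im t>0$, cf.\ \cite{Nakanishi} and appendix E of \cite{Mizera1}. Mizera has also proved crossing symmetry for planar graphs to all orders \cite{Mizera2}. The missing half is the region $\im s\,\im t<0$. There the denominator can vanish on the real integration contour, and it is there that the complex singularities of the acnode graph lie.

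We construct a complex contour which covers this region for every planar graph. It is based on Doob's $h$-transform \cite{Doob}, a standard tool for Markov processes, applied to the dual graph. One may view it as a dual conformal transformation \cite{DHSS,AHPS} acting on Schwinger parameters, although the integral need not have this symmetry. To our knowledge neither this use of the transform nor Theorems 1 and 2 below have appeared before.

The change of variables is derived in section \ref{sec:planar}. In section \ref{sec:npt} it is made complex, which gives a domain for $n$-point functions. The Mandelstam representation, our main result, follows in section \ref{sec:4pt}.

\section{Planar Graphs in Schwinger Parameters}
\label{sec:planar}

\subsection{Faces, Sides and the Cayley Matrix}

Consider a connected one-particle irreducible (1PI) graph with $E$ lines, $L\geq1$ loops and $n$ legs. We call it planar if it is drawn in a disc without crossings, with the legs ending on the boundary. The disc is then divided into $L$ inner faces, labelled $v,w$, and $n$ outer faces, labelled $i,j$ modulo $n$. The labels $a,b$ stand for faces of either kind.

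To each face we assign a momentum $x_a$. The line $e=ab$ between the faces $a$ and $b$ carries $q_e=x_a-x_b$, and leg $i$ carries $p_i=x_i-x_{i+1}$. The inner $x_v$ are the loop momenta, and the invariants are
\begin{equation}
s_{ij}=(x_i-x_j)^2\;,\qquad s_{i,i+1}=p_i^2\;.
\end{equation}
Since the graph is 1PI, each line separates two different faces, at least one of which is inner. The lines bordering the outer face $i$ form \emph{side} $i$. A side may be empty, as when two legs enter at the same vertex. We fix numbers $\mu_i>0$ such that
\begin{equation}
m_e\geq\mu_i\quad\text{for all lines $e$ on side $i$}\;.
\end{equation}

With positive integer powers $\nu_e$ the scalar integral in $d$ dimensions is
\begin{equation}
\label{eq:I}
I=\int\prod_v\frac{d^dx_v}{i\pi^{d/2}}\prod_e\frac1{(m_e^2-q_e^2-i0)^{\nu_e}}=\int_{\al>0} D\al\;e^{-V}\;,\qquad
D\al=U^{-d/2}\prod_e\frac{\al_e^{\nu_e}}{\Gamma(\nu_e)}\frac{d\al_e}{\al_e}\;.
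\end{equation}
To write down $U$ and $V$, define an $L\times L$ matrix $K$ and an $L\times n$ matrix $B$ by
\begin{equation}
K_{vv}=\sum_{e\ \text{bordering}\ v}\al_e\;,\qquad K_{vw}=-\sum_{e=vw}\al_e\quad(v\ne w)\;,\qquad B_{vi}=\sum_{e=vi}\al_e\;.
\end{equation}
The matrix $K$ is positive definite because every inner face is joined to an outer one by a chain of adjacent faces. Its off-diagonal entries are non-positive, so $e^{-\tau K}$ has non-negative entries for $\tau>0$. The same then holds for $K^{-r}=\Gamma(r)^{-1}\int_0^\infty d\tau\,\tau^{r-1}e^{-\tau K}$ with $r>0$. We set
\begin{equation}
H=K^{-1}B\;,\qquad C=B^TK^{-1}B\;.
\end{equation}
As $K$ and $B$ have the same row sums,
\begin{equation}
\label{eq:sums}
H_{vi}\ge0\;,\qquad\sum_iH_{vi}=1\;,\qquad\sum_jC_{ij}=\sum_{e\in\text{side }i}\al_e\;.
\end{equation}
Moreover
\begin{equation}
\label{eq:CP}
C_{ij}=\sum_v\be_{vi}\be_{vj}\;,\qquad\be_{vi}=(K^{-1/2}B)_{vi}\geq0\;.
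\end{equation}

The stationary point of $\sum_e\al_eq_e^2$ is $x_v=\sum_iH_{vi}x_i$, and by \eqref{eq:sums} its value there is $\sum_{i<j}C_{ij}s_{ij}$. The Gaussian integration therefore gives
\begin{equation}
\label{eq:V}
U=\det K\;,\qquad V=\Vv-\sum_{i<j}C_{ij}s_{ij}\;,\qquad\Vv=\sum_em_e^2\al_e\;.
\end{equation}
This formula defines $I$ as a function of independent variables $s_{ij}$, $i<j$.

Let $\kappa_e=m_e^2-\mu_i^2$ for a line on side $i$, and $\kappa_e=m_e^2$ for a line on no side. Then $\kappa_e\ge0$, and the last relation in \eqref{eq:sums} turns \eqref{eq:V} into
\begin{equation}
\label{eq:VY}
V=\sum_e\kappa_e\al_e+\frac12\sum_{i,j}C_{ij}Y_{ij}\;,\qquad Y_{ij}=\mu_i^2+\mu_j^2-s_{ij}\;,
\end{equation}
with $s_{ii}=0$. Note that $Y$ is the Cayley matrix of the \emph{1-loop} graph with masses $\mu_i$, whatever the value of $L$.

We work in either of two settings.
\begin{itemize}
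\item[(A)] \emph{Convergent graphs.} Here $d>0$ and $\Iv=\int D\al\,e^{-\Vv}$ is finite. Lines on no side may be massless.
\item[(B)] \emph{Massive graphs.} All $m_e>0$ and UV divergences are regularised dimensionally. Statements about $I$ refer to each coefficient of its Laurent expansion around the physical dimension.
\end{itemize}

\subsection{Rescaling by a harmonic Function}
\label{sec:doob}

Assume (A) for now. For $z\in\mathbb R^n$ define a positive function on the faces by
\begin{equation}
\label{eq:h}
h_i=e^{z_i}\;,\qquad h_v=\sum_iH_{vi}(\al)\,e^{z_i}\;.
\end{equation}
Since $KH=B$, it is harmonic at each inner face $v$,
\begin{equation}
\label{eq:harm}
\sum_{e=vb}\al_e(h_v-h_b)=0\;,
\end{equation}
where the sum runs over the lines bordering $v$. Our change of variables is
\begin{equation}
\label{eq:map}
\al'_e=h_ah_b\,\al_e\qquad\text{for }e=ab\;.
\end{equation}
It is non-linear because $h$ depends on $\al$. We need three of its properties, and write $\hat h={\rm diag}(h_v)$ and $e^z={\rm diag}(e^{z_i})$.

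\paragraph{Covariance.} Clearly $B'=\hat hBe^z$ and $K'_{vw}=h_vK_{vw}h_w$ for $v\neq w$. On the diagonal \eqref{eq:harm} gives $K'_{vv}=h_v\sum_{e=vb}\al_eh_b=h_v^2K_{vv}$. Hence $K'=\hat hK\hat h$ and
\begin{equation}
\label{eq:cov}
U'=U\prod_vh_v^2\;,\qquad H'=\hat h^{-1}He^z\;,\qquad C'_{ij}=e^{z_i+z_j}C_{ij}\;.
\end{equation}
The coefficient of each invariant is thus multiplied by a constant.

\paragraph{Inverse.} Apply the same construction to $\al'$ with $-z$ in place of $z$. By \eqref{eq:cov} and \eqref{eq:sums} the harmonic function is $\sum_iH'_{vi}e^{-z_i}=1/h_v$, which leads back to $\al$. So \eqref{eq:map} is a diffeomorphism of the region $\al>0$.

\paragraph{Jacobian.} In the variables $\ln\al_e$ the Jacobian matrix is $1_E+\mathcal N\mathcal M$. Here $\mathcal M_{ve}=\partial\ln h_v/\partial\ln\al_e$, and $(\mathcal Nk)_e=k_a+k_b$ for $k\in\mathbb R^L$, with $k=0$ on the outer faces. Its determinant equals $\det(1_L+\mathcal M\mathcal N)$.

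Now $(\mathcal M\mathcal Nk)_v=\delta h_v/h_v$, where $\delta h$ is the response to $\delta\al_e=\al_e(k_a+k_b)$. Vary \eqref{eq:harm}. The term proportional to $k_v$ vanishes by \eqref{eq:harm} itself, and what remains is
\begin{equation}
(K\delta h)_v=-\sum_{e=vb}\al_ek_b(h_v-h_b)\;.
\end{equation}
Adding $(K\hat hk)_v=\sum_{e=vb}\al_e(h_vk_v-h_bk_b)$ gives
\begin{equation}
\big(K(\hat hk+\delta h)\big)_v=h_v\sum_{e=vb}\al_e(k_v-k_b)=(\hat hKk)_v\;.
\end{equation}
Therefore $1_L+\mathcal M\mathcal N=\hat h^{-1}K^{-1}\hat hK$, which has determinant one. The measure $\prod_ed\al_e/\al_e$ is invariant.

\medskip
Substituting \eqref{eq:map} into \eqref{eq:I} and \eqref{eq:VY} we arrive at an exact identity.
\begin{tcolorbox}
For every real $z$, and real invariants for which \eqref{eq:I} converges,
\begin{equation}
\label{eq:master}
I=\int D\al\;\prod_ah_a^{\Delta_a}\;e^{-V_z}\;,\qquad
V_z=\sum_{e=ab}\kappa_e\al_e\,h_ah_b+\frac12\sum_{i,j}C_{ij}\,e^{z_i+z_j}Y_{ij}\;.
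\end{equation}
The weight $\Delta_a$ is the sum of the $\nu_e$ of the lines bordering $a$, minus $d$ if $a$ is an inner face.
\end{tcolorbox}

\section{Analyticity Domain of planar $n$-point Functions}
\label{sec:npt}

We continue \eqref{eq:master} first in $z$ at fixed invariants, and then in the invariants at fixed $z$. Both steps use the scaling relation
\begin{equation}
\label{eq:scale}
\int D\al\;e^{-c\Vv}=c^{-\omega}\Iv\;,\qquad\omega=\sum_e\nu_e-\frac{Ld}2\;,\qquad c>0\;.
\end{equation}

\subsection{Continuation in $z$}

Let $\mathcal E$ be the open set of real invariants for which all $Y_{ij}>0$, and fix a point of $\mathcal E$. Let $z$ range over a compact subset of the tube $|\im z_i|<\pi/4$.

By \eqref{eq:sums} every $h_a$ is a convex combination of the $e^{z_i}$. It therefore stays in a compact subset of the sector $|\arg h|<\pi/4$, $h\neq0$, which does not depend on $\al$. Hence $\prod_ah_a^{\Delta_a}$, taken with principal powers, is bounded, and there is a $c>0$ with
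\begin{equation}
\re(h_ah_b)\geq c\;,\qquad\re(e^{z_i+z_j})\,Y_{ij}\geq c\,(\mu_i^2+\mu_j^2)\;.
\end{equation}
As $\kappa_e$ and $C_{ij}$ are non-negative, $\re V_z\geq c\,\Vv$. By \eqref{eq:scale} and dominated convergence the integral in \eqref{eq:master} is holomorphic in the tube. It is constant for real $z$, and so it is constant throughout. Thus \eqref{eq:master} holds on $\mathcal E$ whenever all $|\im z_i|<\pi/4$.

\subsection{Continuation in the Invariants}

Now take $z=i\varphi$ with $\varphi$ real and $\varphi_*=\max_i|\varphi_i|<\pi/4$. Convexity gives $2^{-1/2}\le\re h_a\le|h_a|\leq1$ and $|\arg h_a|\le\varphi_*$, and therefore
\begin{equation}
\label{eq:hh}
\re(h_ah_b)\geq\tfrac12\cos2\varphi_*\;.
\end{equation}
Define
\begin{equation}
Q_\varphi(\be)=\frac12\sum_{i,j}\re\!\left[e^{i(\varphi_i+\varphi_j)}Y_{ij}\right]\be_i\be_j\;,
\end{equation}
and let $T_\varphi$ be the set of complex invariants for which $Q_\varphi(\be)>0$ for all non-zero $\be$ with non-negative entries.\footnote{That is, $Q_\varphi$ is strictly copositive. For copositivity as a description of the real Euclidean region see \cite{ST}.} This set is open and convex, and it contains $\mathcal E$. On it the function
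\begin{equation}
\label{eq:gamma}
\ga=\min\left\{\tfrac12\cos2\varphi_*\;,\ \min_{\be\geq0,\,\be\neq0}\frac{Q_\varphi(\be)}{(\sum_i\mu_i^2\be_i)(\sum_j\be_j)}\right\}
\end{equation}
is positive and continuous.

By \eqref{eq:CP} the real part of the second term of $V_{i\varphi}$ is a sum of $L$ values of $Q_\varphi$ at non-negative vectors. It is thus at least $\ga\sum_{i,j}\mu_i^2C_{ij}$. With \eqref{eq:hh} and \eqref{eq:sums} we obtain the central estimate
\begin{equation}
\label{eq:key}
\re V_{i\varphi}\;\geq\;\ga\Big(\sum_e\kappa_e\al_e+\sum_{i,j}\mu_i^2C_{ij}\Big)=\ga\,\Vv\;.
\end{equation}
So \eqref{eq:master} with $z=i\varphi$ defines a holomorphic function on $T_\varphi$, of modulus at most $2^{Ld/2}\ga^{-\omega}\Iv$.

The functions for two choices $\varphi$ and $\varphi'$ both equal $I$ on $\mathcal E$. They therefore agree on all of $T_\varphi\cap T_{\varphi'}$, which is convex. This proves the following theorem in setting (A). The extension to setting (B) is given in appendix \ref{app:UV}.

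\begin{tcolorbox}
\textbf{Theorem 1.} In either setting, $I$ continues from $\mathcal E$ to a single-valued holomorphic function on $\bigcup_{\varphi_*<\pi/4}T_\varphi$. There are constants $c$ and $N$, independent of $\varphi$, such that on $T_\varphi$
\begin{equation}
\label{eq:bound1}
|I|\leq c\,\big(1+\max|s_{ij}|\big)^N\ga^{-N}\;.
\end{equation}
The domain depends on the graph only through $\mu_1,\dots,\mu_n$.
\end{tcolorbox}

If all $\varphi_i$ are equal then $h$ is constant and \eqref{eq:map} is the usual common rotation of the Schwinger parameters. The gain comes from unequal angles.

\section{The 4-point Function}
\label{sec:4pt}

Let $n=4$, so that $s=s_{13}=(p_1+p_2)^2$ and $t=s_{24}=(p_2+p_3)^2$. We keep the $p_i^2$ real and fixed, with
\begin{equation}
\label{eq:mass}
p_i^2\leq\mu_i^2+\mu_{i+1}^2\;,\qquad i=1,\dots,4\;.
\end{equation}
Further we set $s_0=(\mu_1+\mu_3)^2$ and $t_0=(\mu_2+\mu_4)^2$.

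\subsection{Analyticity in two cut Planes}

Any $s\notin[s_0,\infty)$ and $t\notin[t_0,\infty)$ can be written as
\begin{equation}
s_0-s=r_se^{i\theta_s}\;,\qquad t_0-t=r_te^{i\theta_t}\;,\qquad r_{s,t}>0\;,\quad|\theta_{s,t}|<\pi\;.
\end{equation}
We choose
\begin{equation}
\label{eq:choice}
\varphi_1=\varphi_3=-\theta_s/4\;,\qquad\varphi_2=\varphi_4=-\theta_t/4\;,
\end{equation}
for which $\varphi_*<\pi/4$.

Adjacent faces contribute $\cos(\varphi_i+\varphi_{i+1})Y_{i,i+1}\be_i\be_{i+1}$ to $Q_\varphi$, and this is non-negative by \eqref{eq:mass}. The terms containing only $\be_1$ and $\be_3$ are
\begin{align}
&\re\Big[e^{-i\theta_s/2}\big((\mu_1\be_1-\mu_3\be_3)^2+r_se^{i\theta_s}\be_1\be_3\big)\Big]\nonumber\\
&\qquad=\cos\frac{\theta_s}2\,\Big[(\mu_1\be_1-\mu_3\be_3)^2+r_s\be_1\be_3\Big]\;\geq\;c_s\,(\mu_1\be_1+\mu_3\be_3)^2\;,
\end{align}
where
\begin{equation}
c_s=\cos\frac{\theta_s}2\;\min\Big\{1,\frac{r_s}{4\mu_1\mu_3}\Big\}\in(0,1]\;.
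\end{equation}
The terms containing only $\be_2$ and $\be_4$ obey the same bound with a constant $c_t$. Hence the point lies in $T_\varphi$, and $\ga\geq{\rm const}\cdot c_sc_t$ with a constant that depends only on the $\mu_i$. No relation between the signs of $\theta_s$ and $\theta_t$ was needed.

Let $\delta_s$ be the distance from $s$ to $[s_0,\infty)$. It equals $r_s$ for $|\theta_s|\le\pi/2$ and $r_s|\sin\theta_s|$ otherwise. In both cases $\delta_s\leq2r_s\cos(\theta_s/2)$, so that $c_s\geq{\rm const}\cdot\delta_s/(1+|s|)$. The same holds for $t$. By Theorem 1, $I$ is holomorphic in the product of the two cut planes, and for some constant $c$ and integer $N$
\begin{equation}
\label{eq:bound2}
|I(s,t)|\leq c\left(\frac{(1+|s|)^2(1+|t|)^2}{\delta_s\,\delta_t}\right)^{N}\;.
\end{equation}

\subsection{The double Dispersion Relation}
\label{sec:DDR}

Take an integer $R>2N$ and the subtracted Cauchy kernel $\mathcal K(s,s')=(s/s')^R/(s'-s)$. Apply Cauchy's theorem to $I(s',t)\,\mathcal K(s,s')$ with a contour at distance $\eps$ from the cut. The large arc drops out by \eqref{eq:bound2}, and the pole at $s'=0$ gives the Taylor polynomial in $s$ of degree $R-1$. Then do the same in $t$.

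To let $\eps\to0$, integrate by parts $N+2$ times in each contour variable. This replaces $I$ by an iterated primitive, which is single-valued because a cut plane is simply connected. Each integration lowers the power of $1/\delta_s$ or $1/\delta_t$ by one, with a logarithm after $N$ steps, so the final primitive is continuous up to both edges of each cut. Each integration also raises the growth at infinity by at most one power, which is offset by the extra derivative on the kernel. The limit therefore exists by dominated convergence. The discontinuities appear as derivatives of continuous functions of polynomial growth, and the integrals below are understood in this sense.

\begin{tcolorbox}
\textbf{Theorem 2 (Mandelstam representation).} Consider a planar 1PI 4-point graph with any number of loops, in setting (A) or (B), and assume \eqref{eq:mass}. Then $I$ is holomorphic for all $s\notin[s_0,\infty)$ and $t\notin[t_0,\infty)$, it obeys \eqref{eq:bound2}, and
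\begin{align}
\label{eq:DDR}
I(s,t)={}&\int_{s_0}^\infty\!ds'\!\int_{t_0}^\infty\!dt'\,\mathcal K(s,s')\,\mathcal K(t,t')\,\rho(s',t')+P(s,t)\nonumber\\
&+\sum_{k=0}^{R-1}\left[t^k\!\int_{s_0}^\infty\!ds'\,\mathcal K(s,s')\rho_k(s')+s^k\!\int_{t_0}^\infty\!dt'\,\mathcal K(t,t')\tilde\rho_k(t')\right].
\end{align}
Here $P$ is a polynomial, and $\rho=(2\pi i)^{-2}\,{\rm disc}_s{\rm disc}_t\,I$, $\rho_k$ and $\tilde\rho_k$ are tempered distributions.
\end{tcolorbox}

The theorem has several consequences.
\begin{enumerate}
\item \emph{Sheets of Landau singularities.} Away from the two real cuts, no solution of the Landau equations is a singularity on the physical sheet. This covers leading and non-leading solutions, negative and complex $\al_e$, and singularities of second and mixed type. The Landau equations never have to be solved, and no assumption on subgraphs is made.

\item \emph{Renormalised amplitudes with spin.} Consider a theory in which all propagators have mass at least $m>0$ and all vertices and numerators are polynomial in the momenta. Let $p_i^2\leq2m^2$ and take $\mu_i=m$.
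\begin{itemize}
\item[-] An integral with a numerator is a finite sum of scalar integrals of the same graph, with raised $\nu_e$ and shifted $d$, times polynomial tensors in the external momenta \cite{Tarasov}. These integrals belong to setting (B).
\item[-] Counterterm graphs arise by contracting subgraphs, which preserves planarity.
\item[-] An amputated reducible planar graph is a product of 1PI blocks and of propagators in $s$ or $t$, up to constant factors. Each non-constant block is a polynomial vertex or a planar 4-point graph in which some legs may share a vertex.
\end{itemize}
At every order the renormalised planar amplitude with a given ordering of the legs is therefore a finite sum of functions of the form \eqref{eq:DDR}, with $s_0=t_0=4m^2$, multiplied by polynomial tensors and one-particle poles. The case $p_i^2=m^2$ is lightest particle maximal analyticity, with polynomial boundedness, for all planar graphs. In particular it holds to all orders in the planar limit of massive matrix field theories. The other orderings give the $(s,u)$ and $(t,u)$ terms of Mandelstam's formula.

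\item \emph{More variables.} For general $n$ choose disjoint pairs $\{i,j\}$ of outer faces, and keep all other invariants real with $Y_{kl}\geq0$. Use \eqref{eq:choice} for each pair and $\varphi_k=0$ for unpaired faces. The same estimate shows that $I$ is holomorphic when each chosen $s_{ij}$ ranges over its own plane, cut along $[(\mu_i+\mu_j)^2,\infty)$. This gives dispersion relations in up to $\lfloor n/2\rfloor$ independent invariants at once.
\end{enumerate}

\subsection{Normal Thresholds: where the Cuts begin}
\label{sec:normal}

A given graph may have its lowest normal threshold above $s_0$, for example if every $s$-channel cut crosses three lines. We show that there is no anomalous threshold in between.

We first note a general property of \eqref{eq:DDR}. Suppose that $I$ continues to $\re s<s_1$ for $t$ in some open set. Smear ${\rm disc}_sI$ with a test function supported below $s_1$. The result is holomorphic in the cut $t$-plane and vanishes on an open set, so it vanishes identically. Its $t$-discontinuity and its Taylor coefficients at $t=0$ give $\rho$ and the $\rho_k$. Hence
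\begin{equation}
\label{eq:support}
\rho(s',t')=0\quad\text{and}\quad\rho_k(s')=0\qquad\text{for }s'<s_1\;,
\end{equation}
and likewise with $s$ and $t$ exchanged.

Let $\ell_s$ be the least total mass of the lines crossed by a path from face 1 to face 3 through inner faces. Then $\ell_s^2\geq s_0$ is the lowest normal threshold in $s$. Define $\ell_t$ in the same way for the faces 2 and 4.\footnote{If there is no such path then $C_{13}=0$, the integral does not depend on $s$, and any value of $\ell_s$ may be used.} Let $y$ be the harmonic function with outer values $(1,0,1,0)$, and let $\bar y=1-y$.

The stationary value used for \eqref{eq:V} is a minimum when the $x_a$ are replaced by real numbers $f_a$. In particular $\sum_e\al_e(f_a-f_b)^2\geq C_{13}(f_1-f_3)^2$. Apply this to $\al'$ with $e^z={\rm diag}(1,\eps,1,\eps)$, for which $C'_{13}=C_{13}$, and let $\eps\to0$. The weights become $\al_ey_ay_b$ and vanish on sides 2 and 4. Choose for $f_a$ the mass-weighted distance from face 1, along paths avoiding the faces 2 and 4, capped at $\ell_s$. Then $|f_a-f_b|\le m_e$ on all lines of non-zero weight. This and the same argument for $t$ give
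\begin{equation}
\sum_em_e^2\al_e\,y_ay_b\geq\ell_s^2\,C_{13}\;,\qquad\sum_em_e^2\al_e\,\bar y_a\bar y_b\geq\ell_t^2\,C_{24}\;.
\end{equation}
Keeping only the lines on the sides, and using \eqref{eq:mass}, we also have
\begin{equation}
\sum_em_e^2\al_e\,(y_a\bar y_b+\bar y_ay_b)\geq\sum_i\mu_i^2\,(C_{i,i-1}+C_{i,i+1})\geq\sum_ip_i^2\,C_{i,i+1}\;.
\end{equation}
The three left-hand sides add up to $\Vv$, so $V\geq0$ at $(s,t)=(\ell_s^2,\ell_t^2)$.

At $s=t=0$ we have $V\geq\ga\Vv$ by \eqref{eq:key}. Since $V$ is affine and non-increasing in $s$ and $t$, it follows that $\re V\geq\eps\ga\Vv$ for $\re s\le(1-\eps)\ell_s^2$ and $\re t\le(1-\eps)\ell_t^2$, with $0<\eps<1$. The undeformed integral is thus holomorphic for $\re s<\ell_s^2$ and $\re t<\ell_t^2$, and \eqref{eq:support} applies.

\begin{tcolorbox}
The lower limits $s_0$ and $t_0$ in \eqref{eq:DDR} may be replaced by the lowest normal thresholds $\ell_s^2$ and $\ell_t^2$ of the graph.
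\end{tcolorbox}

\subsection{The Mass Condition exemplified: the Box Graph}

For equal internal masses $m$ and $p_i^2=M^2$, condition \eqref{eq:mass} reads $M^2\leq2m^2$. It is known that the box violates the Mandelstam representation beyond this value \cite{M59,Tarski}. We include a short verification.

Let $\xi=M^2-2m^2$ with $0<\xi<2m^2$. In $d=4$ the box is the integral of $F^{-2}$ over the simplex $\sum_i\al_i=1$, with
\begin{equation}
F=m^2(\al_{13}^2+\al_{24}^2)-\xi\,\al_{13}\al_{24}-s\,\al_1\al_3-t\,\al_2\al_4\;,\qquad\al_{ij}=\al_i+\al_j\;.
\end{equation}
From $4\al_1\al_3\le\al_{13}^2$ one finds $\re F>0$ for $\re t<0$ and $\re s<s_1=4m^2-\xi^2/m^2$, and likewise with $s$ and $t$ exchanged. Suppose that a representation of the form \eqref{eq:DDR} held, with any real thresholds. By \eqref{eq:support}, $I$ would be regular for all real $s,t<s_1$.

However at $s=t=s_2=4m^2-2\xi$, which lies below $s_1$,
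\begin{equation}
F=\frac\xi2(\al_{13}-\al_{24})^2+\frac{s_2}4\left[(\al_1-\al_3)^2+(\al_2-\al_4)^2\right]\;.
\end{equation}
This has a non-degenerate zero at $\al_i=1/4$, where $F^{-2}$ is not integrable. So $I\to\infty$ as $s=t$ increases to $s_2$, which is a contradiction.

For $M^2<4m^2$, therefore, \emph{all} equal-mass planar graphs obey the Mandelstam representation if and only if $M^2\leq2m^2$. Higher loops impose no condition beyond the 1-loop one. This is consistent with the acnode graph, whose acnodes appear only when two of its legs reach $p_i^2=(4+2\sqrt2)m^2$ \cite{acnode,Mizera1}.

\section{Outlook}

For planar graphs with light external legs, the physical sheet is the full product of two planes cut along the real axis from the normal thresholds. The reason is that \eqref{eq:map} rotates the coefficients of $s$ and $t$ independently, while the maximum principle keeps every Schwinger parameter in the right half-plane.

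Two questions remain open. First, we have not proved the conjecture for non-planar graphs. They have no dual graph, and it is not clear what should replace \eqref{eq:map} when all three channels are present. Second, our result holds order by order. The number of subtractions $R$ may grow with the order, so nothing is claimed about the sum of the perturbative series.

For $n\geq5$ it would be useful to describe the domain of Theorem 1 more explicitly. This is a problem about a single $n\times n$ matrix, and its solution would apply at every loop order.

\appendix

\section{UV-divergent Graphs}
\label{app:UV}

Here we prove Theorem 1 in setting (B), using the sector method of Hepp and Speer \cite{Hepp,Speer}. The one additional point is that $h$ is smooth in each closed sector.

Split the integration region according to the ordering of the $\al_e$. In the sector $\al_1\geq\dots\geq\al_E$ put $\al_e=\lambda\,\tau_2\cdots\tau_e$, with $\lambda>0$ and $\tau\in[0,1]^{E-1}$. The standard factorisation of the first Symanzik polynomial reads
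\begin{equation}
U=\lambda^L\,u(\tau)\prod_{j=2}^E\tau_j^{L_j}\;,
\end{equation}
where $L_j$ is the number of loops formed by the lines $j,\dots,E$, and $u$ is a polynomial with non-negative coefficients and $u(0)=1$.

By Cramer's rule $UH_{vi}/\lambda^L$ is a polynomial in $\tau$. Since $0\leq H_{vi}\leq1$, it is bounded on the cube by a constant times $\prod_j\tau_j^{L_j}$, and so it is divisible by this monomial. Thus $H_{vi}$ is a polynomial divided by $u$ and is smooth on the closed cube. The same follows for $h_a$, for $C/\lambda=B^TH/\lambda$ and for $W=V_{i\varphi}/\lambda$.

After integration over $\lambda$ the sector contributes to \eqref{eq:master}
\begin{equation}
\label{eq:sector}
\frac{\Gamma(\omega)}{\prod_e\Gamma(\nu_e)}\int_0^1\prod_{j=2}^Ed\tau_j\,\tau_j^{\omega_j-1}\;g(\tau)\;,\qquad g=u^{-d/2}\,W^{-\omega}\prod_ah_a^{\Delta_a}\;,
\end{equation}
with $\omega_j=\sum_{e\geq j}\nu_e-L_jd/2$. For $0<d<2$ the exponents $\omega$ and $\omega_j$ are positive. Then $\Iv$ is finite, and the results for setting (A) apply.

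The estimate \eqref{eq:key} does not involve $d$, and it gives $\re W\geq\ga\min_em_e^2$. Also $\re h_a\geq2^{-1/2}$ and $u\geq1$. Hence $g$ is smooth in $\tau$, entire in $d$ and holomorphic on $T_\varphi$. The function $W$ and each of its $\tau$-derivatives are bounded by a constant times $1+\max|s_{ij}|$, uniformly in $\varphi$. Each $\tau$-derivative of $g$ therefore obeys a bound of the form \eqref{eq:bound1}, uniformly for $d$ in a compact set.

Repeated use of
\begin{equation}
\int_0^1d\tau\,\tau^{r-1}g(\tau)=\frac{g(1)}r-\frac1r\int_0^1d\tau\,\tau^{r}g'(\tau)
\end{equation}
in each variable continues \eqref{eq:sector} to a meromorphic function of $d$. The possible poles do not depend on $\varphi$ or on the invariants. On a small circle around the physical dimension only finitely many derivatives of $g$ occur. The Laurent coefficients are Cauchy integrals over this circle, so they are holomorphic on $T_\varphi$ and obey \eqref{eq:bound1}.

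Finally, the sums over sectors for $\varphi$ and $\varphi'$ agree on $T_\varphi\cap T_{\varphi'}$ for $0<d<2$, and hence for all $d$. For $\varphi=0$ the sum is the dimensionally regularised integral. This completes the proof of Theorem 1. The argument uses the kinematics only through a bound of the form \eqref{eq:key}, so it also applies to the undeformed integral in section \ref{sec:normal}.

\section{Conventions}

The metric is mostly minus and all external momenta are incoming, so that $s+t+u=\sum_ip_i^2$ for $n=4$. The discontinuity is ${\rm disc}_sI=I(s+i0,t)-I(s-i0,t)$. The physical sheet is the one reached from real $s,t<0$ without crossing the cuts.

\end{document}
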